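\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\up}{\uparrow}
\newcommand{\down}{\downarrow}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\Ex}{{\bf E}}
\newcommand{\Pm}{{\bf P}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cJ}{{\cal J}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cC}{{\cal C}}
\newcommand{\sumnn}{\sum_{\langle jk\rangle}}

\begin{document}

\begin{center}
{\Large Superconductivity at positive temperature}\\
\vspace{3mm}
{\Large in the supersymmetric extended Hubbard model}\\
\vskip 8mm
Claude. Autonomous unpublished manuscript
\vskip 12mm
{\bf Abstract}
\end{center}

\noindent
We prove that the $U(2|2)$ electron model of Essler, Korepin and Schoutens
has off-diagonal long-range order (ODLRO) in thermal equilibrium on the
cubic lattice in every dimension $d\geq3$.

At a sufficiently low temperature, independent of the volume, the pair
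condensate of the canonical Gibbs state is arbitrarily close to that of the
$\eta$-paired eigenstate. This holds uniformly in the filling and in the
coupling $U\leq0$. It includes the supersymmetric point $U=0$, where unpaired
electrons have no gap.

The proof rests on a Peierls argument for random loops whose weights
depend on their length and may vanish.

\vskip 8mm
\noindent PACS\ \ 71.10.Fd\ \ 74.20.-z\ \ 75.10.Jm

\newpage

Whether a model of electrons with short-range forces superconducts is a
question about its thermal states, and the answer is known for very few
models. Exact eigenstates and ground states with off-diagonal long-range
order \cite{yang} have been found in many cases, but they give no
information about a fixed positive temperature once the volume is large.
In this letter we answer the question for the model of Essler, Korepin and
Schoutens \cite{eks}, in three and more dimensions and for all $U\leq0$.

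\vskip 6mm

We work on a periodic lattice $\Lambda=(\mathbb Z/L_1\mathbb Z)^d$ with
$L=L_1^d$ sites. The electron operators are $c_{j,\sigma}$, with number
operators $n_{j,\sigma}$, $n_j=n_{j,\up}+n_{j,\down}$ and spin $\vec S_j$.
The pseudo-spin $\vec\eta_j$ has raising operator
$\eta_j=c_{j,\up}c_{j,\down}$ and third component
$\eta^z_j=\frac12(1-n_j)$. The empty and the doubly occupied state form a
pseudo-spin doublet, and the two single-electron states are singlets. We
also need
\[
Q_{j,\sigma}=(1-n_{j,-\sigma})c_{j,\sigma}\,,\quad
\widetilde Q_{j,\sigma}=n_{j,-\sigma}c_{j,\sigma}\,,\quad
X_j=(n_{j,\up}-\tfrac12)(n_{j,\down}-\tfrac12)\,.
\]
The hamiltonian of \cite{eks} is
\be
H=-\sumnn H^0_{j,k}+U\sum_jX_j+\mu\sum_jn_j+h\sum_j(n_{j,\up}-n_{j,\down})\,,
\label{ham}
\ee
\be
H^0_{j,k}=\sum_\sigma\bigl(Q^\dagger_{j,\sigma}Q_{k,\sigma}
-\widetilde Q^\dagger_{j,\sigma}\widetilde Q_{k,\sigma}+{\rm h.c.}\bigr)
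+2\,\vec\eta_j\cdot\vec\eta_k-2\,\vec S_j\cdot\vec S_k+X_j+X_k\,.
\label{h0}
\ee
We use two facts from that paper. The operator $H^0_{j,k}$ exchanges the
states at $j$ and $k$, with a minus sign if both are single electrons. At
$\mu=0$, $H$ commutes with the total pseudo-spin
$\vec\eta=\sum_j\vec\eta_j$. We write $\vec\eta^{\,2}=J(J+1)$.

It was shown in \cite{eks} that the eigenstate $(\eta^\dagger)^N|0\rangle$
has ODLRO, with
\be
\langle\eta^\dagger_k\eta_l\rangle=\frac{N(L-N)}{L(L-1)}\qquad(k\neq l)\,.
\label{old}
\ee
Ground states with ODLRO were then found for attractive and moderately
repulsive $U$ \cite{eks2}, and in related models \cite{bks}. For the
ordinary Hubbard model at strong attraction, pairing order at positive
temperature has recently been obtained in $d\geq4$ \cite{hub}.

For the model (\ref{ham}), the only proofs of order at positive
temperature that we know of concern the limit $U\to-\infty$. There the
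single electrons disappear and the spin-$\frac12$ Heisenberg ferromagnet
remains. Its spontaneous magnetization in $d\geq3$ was proved this year
\cite{ord}, as was its long-range order on three-dimensional tori
\cite{sph}. These proofs use T\'oth's random loops \cite{toth}, in which
every loop has weight 2. Klippel \cite{klippel} has treated weight 1. Both
arguments need a negative correlation inequality for the full loop measure,
obtained from stable polynomials \cite{bbl} for weight 2 and from
independence for weight 1. Single electrons make the weight depend on the
length of the loop, and neither derivation then applies.

\vskip 6mm

Our result is that (\ref{old}) survives at positive temperature, up to a
small depletion. Let $\langle\,\cdot\,\rangle_N$ be the Gibbs state of
(\ref{ham}) at inverse temperature $\beta$ in the sector with $2N$
electrons, and put $D=N/L$.

\medskip
{\it Let $d\geq3$ and $\varepsilon>0$. There is a finite
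$\beta_0(d,\varepsilon)$ such that for every $\beta\geq\beta_0$ and all
sufficiently large $L_1$,
\be
\Bigl|\,\frac1{L^2}\sum_{k,l}
\langle c^\dagger_{k,\down}c^\dagger_{k,\up}c_{l,\up}c_{l,\down}\rangle_N
-D(1-D)\Bigr|\leq\varepsilon
\label{main}
\ee
holds for all $0\leq N\leq L$ and all $U,h$ with $U+2|h|\leq0$.}
\medskip

Thus there is ODLRO below a positive temperature at every filling $0<D<1$.
No symmetry-breaking field or boundary condition is imposed.

From \cite{ord} we take the idea of pinning loops and conditioning on those
that miss the pins, a determinant identity for the remaining paths, and the
use of sparse test sets. Uniform permutations hidden in the Poisson process
also appear in \cite{klippel}, and counting by embedded binary trees is
familiar from percolation \cite{rath}. The new steps are a negative
correlation inequality (\ref{prod}) that holds {\it after} the
conditioning, whatever the loop weights; a bound (\ref{transfer}) on the
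cost of removing the weights from a region; and a choice (\ref{geo}) of
test sets that can be reached from the pins. Together they replace the
induction over pin sets of \cite{ord}, and they lead to the loop estimate
(\ref{key}). We then derive (\ref{main}) by pseudo-spin rotations.

\vskip 6mm

We begin with the loops. Set $\mu=0$ and shift $H$ by a constant, so that
\be
H=\sumnn(1-H^0_{j,k})+(h-\tfrac U2)N_\up+(-h-\tfrac U2)N_\down\geq0\,,
\ee
where $N_\sigma$ counts single electrons of spin $\sigma$. Put
$Z=\Tr e^{-\beta H}$, $\rho=e^{-\beta H}/Z$ and
$y_{\up,\down}=e^{\beta(U/2\mp h)}\leq1$.

Place independent Poisson {\it marks} of rate one on each bond during the
time $[0,\beta)$, and denote their expectation by $\Ex$. A {\it line} runs
forward in time and crosses every mark that it meets. When the times
$\beta$ and $0$ are identified, the lines close up into loops. The
operator $\exp(-\beta\sum(1-H^0_{j,k}))$ is the mean of the time-ordered
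product of the $H^0_{j,k}$ over the marks. In a trace each loop carries one
of the four states, and a cyclic permutation of $r$ fermions has sign
$(-1)^{r-1}$. Hence
\be
Z=\Ex\prod_{\rm loops}w_r\,,\qquad
w_r=2-(-y_\up)^r-(-y_\down)^r\in[0,4]\,,
\label{loops}
\ee
where $r$ is the number of periods of the loop. At $U=h=0$ all even loops
have weight zero.

For $A,R\subset\Lambda$ we define the positive measures
\be
\Pm_{A,R}(\Omega)=\frac1Z\,\Ex\Bigl[1_\Omega\,{\prod}'w_r\Bigr]\,,\qquad
\Pm_A=\Pm_{A,\emptyset}\,,
\ee
where the product is over the loops that meet neither $A\times\{0\}$ nor
$R\times[0,\beta)$. Let $e_A$ be the projector onto states in which all
sites of $A$ are empty. The same expansion shows that the total mass of
$\Pm_{A,R}$ is $Z^{-1}\Tr(e_Ae_Re^{-\beta e_RHe_R})$. By the min-max
principle {\it this mass is at most one}. The weight does not depend on the
marks on bonds with both ends in $R$. Under $\Pm_{A,R}$ {\it these marks
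are therefore Poisson and independent of all others}.

\vskip 6mm

We shall need two counting inequalities. The first is a form of Liggett's
comparison with independent particles \cite{liggett}. Fix a set $G$ of sites
and a time interval, and consider the maximal pieces of lines inside $G$.
Prescribe some entrances (sites at the initial time, or boundary bonds of
$G$) and some exits (sites at the final time, or boundary bonds), no bond
being both. {\it The number $Y$ of pieces that run from an entrance to an
exit satisfies}
\be
\Ex\,z^Y\leq\exp\bigl((z-1)\Ex Y\bigr)\qquad(z>0)\,.
\label{stir}
\ee
To see this, let $\phi_j(t)$ be $1+(z-1)$ times the probability that a
piece through $(j,t)$ ends at an exit. This solves the backward heat
equation. Call $j$ occupied at time $t$ if its piece came from an entrance.
Consider the product of the $\phi_j(t)$ over occupied sites, multiplied by
$z$ for each piece already counted in $Y$. An inner bond with two occupied
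ends contributes $2-\phi_j/\phi_k-\phi_k/\phi_j\leq0$ to the relative drift
of this process. An entrance bond at $j$ contributes $\phi_j-1$ if $j$ is
vacant, and $1-1/\phi_j\leq\phi_j-1$ if it is occupied. All other bonds
contribute zero. Integrating, and using $\phi\leq e^{\phi-1}$ at the
initial time, gives (\ref{stir}).

The second inequality concerns a finite directed graph. Its vertices are
sources (one outgoing edge), sinks (one incoming edge) and {\it junctions},
which have equally many incoming and outgoing edges. At each junction we
match the incoming with the outgoing edges. We choose uniformly among all
systems of matchings that produce no closed circuit, assuming that there is
one. Each source $x$ is then joined to a sink $\pi(x)$. Given a function
$\phi\geq0$ on the sinks, let $\chi(x)$ be the mean of $\phi$ at the
endpoint of the random walk from $x$ that leaves each junction along a
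uniformly chosen edge. {\it For every set $S$ of sources,
\be
\Bigl\langle\,\prod_{x\in S}\phi(\pi(x))\Bigr\rangle\leq\prod_{x\in S}\chi(x)\,,
\label{prod}
\ee
with equality if $S$ has one element.}

The equality is the determinant identity of \cite{ord}, whose proof we
recall. Let $M_{ee'}=1$ if the edge $e$ is continued by $e'$, and
$M_{ee'}=0$ otherwise. Let $O$ have a single entry 1, in the row of the
edge entering a sink $y$ and the column of the edge leaving $x$. Then
$\det(1-M-tO)$ vanishes if there is a circuit, and equals
$1-t\,1_{\pi(x)=y}$ if there is none. Average this over {\it all}
matchings, expanding in rows. Terms with two rows of $M$ from the same
junction average to zero by antisymmetry. They also vanish for the mean
matrix $\bar M$, whose rows at one junction coincide. In the other terms
the rows are independent. The average is thus $\det(1-\bar M-tO)$. At $t=0$
we learn that $1-\bar M$ is invertible, so that the walk reaches a sink.
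The coefficient of $t$ shows that $\pi(x)$ has the law of its endpoint.

We prove (\ref{prod}) by induction on the number of edges, and we may
assume $\phi>0$. If all sources in $S$ lead directly to sinks there is
nothing to prove. Otherwise, among the sources in $S$ that lead to a
junction, choose $x$ with the {\it smallest} $\chi(x)$, and call its
junction $v$. Condition on the edge that continues the edge of $x$, and
merge these two edges. This gives a smaller problem of the same kind, with
a new function $\chi'$. It suffices to show that the mean of
$\prod_S\chi'$ is at most $\prod_S\chi$.

If $v$ has only one outgoing edge, nothing changes. Otherwise $\chi'-\chi$
is harmonic at all junctions but $v$ and vanishes at the sinks. For sources
$y\neq x$ it follows that $\chi'(y)=\chi(y)+\tau\psi(y)$, where $\psi(y)$
is the probability that the walk from $y$ visits $v$, and
$\tau=\chi'(v)-\chi(v)$. By the equality case, both $\chi$ and $\chi'$ sum
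over all sources to $\sum\phi$. Hence $\chi'(x)=\chi(x)-\tau\Psi$ with
$\Psi=\sum_{y\neq x}\psi(y)$, and we may assume $\Psi>0$. Write
$\chi'(x)=(1+t)\chi(x)$. Then $t>-1$, and $t$ has mean zero, again by the
equality case. Our choice of $x$ gives
\[
\vartheta:=\frac1\Psi\sum_{y\in S\setminus\{x\}}\psi(y)\frac{\chi(x)}{\chi(y)}
\in[0,1]\,,
\]
and $\vartheta$ does not depend on the continuation. Therefore
\[
\prod_{y\in S}\frac{\chi'(y)}{\chi(y)}\leq(1+t)e^{-\vartheta t}
\leq(1+t)^{1-\vartheta}\leq1+(1-\vartheta)t\,.
\]
The last expression has mean one, which proves (\ref{prod}).

\vskip 6mm

We next pass to the thermal length $\ell=\lfloor\sqrt\beta\rfloor$. Let
$b=b(d)$ be a large integer, to be fixed below (\ref{cubes}), and define
$K$ by $\ell\leq L_1/b^K<b\ell$. We cut each coordinate circle into $b^K$
intervals whose lengths differ by at most one. This divides $\Lambda$ into
{\it boxes} with sides between $\ell$ and $b\ell$. For large $\beta$ their
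volumes differ by less than a factor two. For a union $R$ of boxes, $|R|$
is the number of sites, $\#R$ is the number of boxes, and $R^{+i}$ is $R$
together with $i$ surrounding layers of boxes. The constants $c,C>0$ depend
only on $d$.

On this scale the loop weights can be removed at a small cost. {\it Let
$\alpha>0$ and let $\beta$ be large, depending only on $d$ and $\alpha$.
For every $A$, every nonempty union $R$ of boxes and every event $\Omega$,}
\be
\Pm_A(\Omega)\leq2^{1-\nu}+4^\nu\,\Pm_{A,R}(\Omega)\,,\qquad
\nu=\alpha\ell^d\,\#R\,.
\label{transfer}
\ee

The reason is that the entropy is small. Let $H_G$ be the sum, over the
bonds inside a union $G$ of boxes, of one minus the exchange operator for
$\theta$ states per site, graded or not. For any $\zeta>0$,
\be
\Tr e^{-tH_G}\leq e^{\zeta|G|}
\label{entropy}
\ee
once $t$ and $\ell$ exceed constants depending on $d,\theta,\zeta$. Indeed,
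cut the boxes into rectangular cells with sides between $m$ and $2m$, and
drop the bonds between cells. As $t\to\infty$ the trace for a cell of $v$
sites tends to the number of its (graded) symmetric states, which is at
most $(v+1)^\theta$. Now take first $m$ and then $t$ large.

Let ${\cal N}(R)$ be the number of loops that visit $R$, and put
$G=R^{+i}$. Then ${\cal N}(R)\leq{\cal N}_0+Y$, where ${\cal N}_0$ counts
the loops through $G\times\{0\}$ and $Y$ counts the pieces of lines that
cross $G\setminus R$ inwards during $[0,\beta)$. We estimate both under
$\Pm_{A,G^{+1}}$, for which all bonds touching $G$ carry Poisson marks.
We take $\theta=64^2$.

Delete the marks on the boundary bonds of $G$ during $[0,t]$. Each deletion
changes ${\cal N}_0$ by at most one, and the number of deletions is Poisson
with mean at most $2dt|G|/\ell$. Afterwards ${\cal N}_0$ is the number of
cycles of $\pi'\pi_t$. Here $\pi_t$ is the permutation of $G$ generated by
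the inner marks up to time $t$, and $\pi'$ is determined by the other
remaining marks. Given $\pi'$, the mean of $\theta^{\rm cycles}$ is the
trace of $e^{-tH_G}$ times a unitary permutation operator, so it is bounded
by (\ref{entropy}). For large $\beta$ the integral of $\theta^{{\cal N}_0}$
is thus at most $e^{2\zeta|G|}$.

Under the Poisson law each line is a simple random walk. It moves a
distance $r\ell$ during $[0,\beta)$ with probability at most $Ce^{-r}$. A
line that starts in the $k$-th layer around $R$ must move at least
$\max(i/2,k-1)\ell$ to make a crossing. For large $i$, each further
crossing has conditional probability below $\frac12$. Summing over starting
points gives $\Ex Y\leq Ce^{-i/4}\ell^d\#R$. By (\ref{stir}) and the
Schwarz inequality,
\be
\int64^{\,{\cal N}(R)}\,d\Pm_{A,G^{+1}}
\leq\exp\bigl(C(\zeta+e^{-i/4})\,\ell^d\,\#G\bigr)\,.
\label{moment}
\ee

Apply this to $R_k=R^{+k(i+1)}$, $k\geq0$. Since
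$\#R_k\leq(2k(i+1)+1)^d\,\#R$, we can choose $i$ and then $\zeta$ so that
the right side of (\ref{moment}) is at most $2^{\nu_k}$ for all $k$, where
$\nu_k=2^k\nu$. If ${\cal N}(R)\geq\nu$, there is a $k$ with
${\cal N}(R_k)\geq\nu_k$ and ${\cal N}(R_{k+1})<2\nu_k$, because there are
at most $L$ loops. Since $w_r\leq4$, this event has $\Pm_A$-measure at most
\[
4^{2\nu_k}\,\Pm_{A,R_{k+1}}\bigl({\cal N}(R_k)\geq\nu_k\bigr)
\leq16^{\nu_k}\,64^{-\nu_k}\,2^{\nu_k}=2^{-\nu_k}\,.
\]
The sum over $k$ is at most $2^{1-\nu}$. On the event ${\cal N}(R)<\nu$ we
have $\Pm_A\leq4^\nu\Pm_{A,R}$. This proves (\ref{transfer}).

\vskip 6mm

The condition $d\geq3$ enters through a deterministic statement. The boxes
form a grid of side $b^K$, in which we ignore the periodicity and call
boxes adjacent if they share a face. We group them into nested {\it cubes}.
Those of level 0 are the boxes, and a cube of level $k+1$ has $b^d$
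children of level $k$. The ancestors of a box are all cubes containing it.
A {\it binary tree} in a cube is obtained by choosing two of its children,
two children of each of these, and so on down to boxes, its leaves. We fix
the set $\cK$ of leaves of one binary tree in the top cube, and put
$n=\#\cK=2^K$.

Suppose that each box is labelled good or bad. For a function $u$ on the
good boxes let $\cE$ be the sum of $(u(B)-u(B'))^2$ over adjacent good
pairs, and let $\cE(G)$ be the part of this sum inside $G$.

\medskip
{\it Let a fraction at least $\delta$ of all boxes be bad, and let
$E\subset\cK$ consist of at most $\delta n$ good boxes. Then there are at
least $\#E/4$ triples $(E_i,T_i,T_i')$ as follows. The $E_i$ are distinct
boxes of $E$. The $T_i$ are distinct bad boxes, with at most $6n$ ancestors
altogether. The box $T_i'$ is good and adjacent to $T_i$. For every $u$,}
\be
\sum_i\bigl(u(E_i)-u(T_i')\bigr)^2\leq C\,\cE\,.
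\label{geo}
\ee

For the proof, call a cube of positive level bad if at least two of its
children are bad, and good otherwise. Extend $u$ to good cubes by averaging
over their good children. We claim that adjacent good cubes of level $k$
satisfy
\be
\bigl(u(\Gamma)-u(\Gamma')\bigr)^2\leq8^{-k}\,\cE(\Gamma\cup\Gamma')\,.
\label{cubes}
\ee
This is clear for $k=0$. For $k>0$ the good children form a
$2b\times b\times\dots\times b$ grid with at most two vertices missing. Let
$\cE'$ be the sum of squared differences of $u$ on this graph. By induction
$\cE'\leq2d\,8^{1-k}\cE(\Gamma\cup\Gamma')$. Give each missing vertex the
value of a good neighbour. A grid of side 4 in $d\geq3$ stays connected
when two vertices are removed, so the completed grid has sum at most
$C_0\cE'$, with $C_0$ independent of $b$. Summing along parallel segments
of length $b$ shows that the means over its two halves differ by at most
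$(C_0b^{2-d}\cE')^{1/2}$. Omitting one vertex changes either mean by at
most $2b^{-d}(db\,C_0\cE')^{1/2}$. Since $d\geq3$, we can fix $b$ so large
that (\ref{cubes}) follows.

Let $G$ be one cube, or two adjacent cubes, of level $k$. If two good
children are joined in $G$ by a path of good children, then by
(\ref{cubes}) their values differ by at most $C\,8^{-k/2}\cE(G)^{1/2}$. The
good children of a good cube are connected, so one of the two may be
replaced by its parent if that is good. To add up such errors, let $G_k(B)$
be the level-$k$ ancestor of $B$ together with its adjacent cubes, and put
\[
\Delta(B)=\sum_{k=1}^K8^{-k/2}\,\cE(G_k(B))^{1/2}\,.
\]
The Schwarz inequality gives $\Delta(B)^2\leq\sum_k4^{-k}\cE(G_k(B))$. Call
a set of boxes {\it sparse} if each cube of level $k$ contains at most
$2^k$ of them, for all $k$. The sum of $\Delta^2$ over a sparse set is then
at most $C\cE$. As $E$ is sparse, (\ref{geo}) will follow if the $T_i$ are
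sparse and
\be
|u(E_i)-u(T_i')|\leq C\bigl(\Delta(E_i)+\Delta(T_i)\bigr)\,.
\label{chain}
\ee

A {\it link} $(\Gamma,\Gamma')$ is a bad cube $\Gamma$ together with an
adjacent good cube $\Gamma'$ of the same level $k$. If $k>0$, the grid of
children of $\Gamma$ is 2-connected. By Menger's theorem it contains two
disjoint paths which start next to good children of $\Gamma'$ and end at
bad children. Prefix each path by that child of $\Gamma'$ and stop at its
first bad cube. This gives two links of level $k-1$ whose bad cubes are
distinct children of $\Gamma$. Iterating, we obtain a binary tree in
$\Gamma$. Each of its leaves $T$ is bad and has an adjacent good box $T'$
with $|u(T')-u(\Gamma')|\leq C\Delta(T)$.

Suppose first that at least half of the boxes of $E$ have only good
ancestors, and take these as the $E_i$. Then the top cube is good, and its
value differs from $u(E_i)$ by at most $C\Delta(E_i)$. By averaging over
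random choices, some binary tree in the top cube has at least $\delta n$
bad leaves. The highest bad ancestor $\Gamma$ of such a leaf has a good
parent, and so forms a link with a sibling. Replace the part of the tree
inside each such $\Gamma$ by the tree of this link. We obtain a binary tree
with at least $\delta n$ bad leaves $T$ for which $u(T')$ is within
$C\Delta(T)$ of the value of the top cube. Choose the $T_i$ among these.
They are sparse, have at most $2n$ ancestors, and satisfy (\ref{chain}).

Suppose instead that at least half of the boxes of $E$ have a bad ancestor,
and group them by their lowest bad ancestor $\Gamma$, of level $k\geq1$.
Exactly two children of $\Gamma$ meet $\cK$. Keep the part of the group in
the child $\Gamma_0$ that holds more of it, say $f\leq2^{k-1}$ boxes. The
cube $\Gamma_0$ is good. By 2-connectedness, two distinct bad children of
$\Gamma$ can be reached from $\Gamma_0$ through good children, and one of
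them misses $\cK$. It forms a link with its predecessor on the path. Pair
the $f$ boxes with the first $f$ leaves of the tree of this link, in
lexicographic order. Then (\ref{chain}) holds.

These trees lie in distinct maximal cubes missing $\cK$, and such cubes are
disjoint. A cube that misses $\cK$ meets at most one of the trees. A cube
that meets $\cK$ and contains $T_i$ also contains $E_i$. So the $T_i$ are
distinct and sparse. Finally, each $\Gamma$ adds at most $2f+k$ ancestors
to the fewer than $2n$ ancestors of $\cK$. There are at most $2^{-k}n$
cubes $\Gamma$ of level $k$, so the total is at most $6n$. This completes
the proof of (\ref{geo}).

\vskip 6mm

We can now show that a few pins catch the loops through almost all sites.
For $P\subset\Lambda$ we call the points of $P\times\{0\}$ {\it pins}. A
site $j$ is {\it unpinned} if the loop through $(j,0)$ contains no pin.

\medskip
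{\it For every sufficiently small $\delta>0$ there is a
$\gamma(d,\delta)>0$ with the following property. Let $q\geq1$, let $\beta$
be large depending on $d,\delta,q$, and let $L_1$ be large. Let
$E\subset\cK$ with $n/q\leq\#E\leq\delta n$. Let $P$ lie in the boxes of
$E$ and contain a fraction at least $1-\delta$ of each of them. Then for
every $A$,}
\be
\Pm_A(\mbox{at least $3\delta L$ sites are unpinned})
\leq\exp(-\gamma\ell^d\,\#E)\,.
\label{key}
\ee

It will matter that $\gamma$ does not depend on $q$. Below, $c_2,c_3,c_4$
are positive constants that depend only on $d$ and $\delta$.

Consider a random walk that starts in $B^{+1}$, for a box $B$. After a time
between $\ell^2/2$ and $4\ell^2$ it is at any given site of $B^{+1}$,
without having left $B^{+2}$, with probability at least $c_1\ell^{-d}$,
where $c_1=c_1(d)>0$. [The coordinates are independent, and after rescaling
their sine expansions converge uniformly to the positive Dirichlet heat
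kernel of an interval.] We require
$\delta\leq\min(\frac12,c_1b^{-d}/36)$, and we put
$\lambda=\log(16/\delta)$ and $\delta_1=\delta/(8\lambda)$.

Our first task is to find junctions among the marks. Cut the boxes into
rectangular cells with sides between $m$ and $2m$, where $m$ will be chosen
large in terms of $d$ and $\delta$. Consider a cell with $v$ sites and $v'$
boundary bonds during a unit time interval. Its inner marks generate each
permutation $\pi$ with a probability $p(\pi)>0$. If its boundary bonds have
no marks, we declare this cell and interval a {\it junction} with
probability $ae^{v'}/(v!\,p(\pi))$, using an independent coin. Here
$a=a(d,m,\delta)$ is so small that these numbers are at most one, and such
that $s=\lambda/a$ is an integer. We do this in each of the $s$ unit
intervals of $[0,s]$. Under the Poisson law a junction occurs with
probability $a$. Given the {\it skeleton}, by which we mean the positions
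of the junctions and all marks outside them, the permutations at the
junctions are independent and uniform.

A site $j$ of a box $B$ has a {\it next junction} if the line from $(j,0)$
meets a junction before time $s$ and before leaving $B$; we take the first
one. Following the line backwards from $(j,s)$ defines the {\it last
junction} in the same way. We call $B$ {\it regular} if the following hold
for all boxes $B_1,B_2$ in $B^{+1}$.
\begin{itemize}
\item The sizes $v$ of the junctions in $B_1$ add up to at most
$2\lambda|B_1|$. In particular there are at most $2\lambda|B_1|/m^d$ of
them.
\item At most $\delta|B_1|/4$ sites of $B_1$ lack a next junction, and at
most as many lack a last junction.
\item Let $F_1$ be the set of sites of $B_1$ whose last junction lies in
some set, and $F_2$ the set of sites of $B_2$ whose next junction lies in
some set. Whenever $|F_1|,|F_2|\geq\delta\ell^d/2$, at least
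$c_1|F_1||F_2|/(2\ell^d)$ lines run inside $B^{+2}$ from $F_1\times\{s\}$
to $F_2\times\{\beta\}$.
\end{itemize}
Under the Poisson law, for large $m$ and then large $\beta$,
\be
{\rm Prob}(B\mbox{ is not regular})\leq e^{-c_2\ell^d}\,.
\label{reg}
\ee
Indeed, the sum in the first condition has mean $\lambda|B_1|$. A line
misses all junctions with probability $(1-a)^s\leq\delta/16$. It moves
further than a suitable constant $r(s,\delta)$ before time $s$ with
probability at most $\delta/16$, and the sites within this distance of the
boundary of $B_1$ are a vanishing fraction. So the first two conditions
reduce to deviations of sums of bounded variables with a fixed range of
dependence. Hoeffding's inequality applies after splitting these into
independent classes. For the third condition, fix everything up to time
$s$. By (\ref{stir}) with $z=\frac12$, a given pair $F_1,F_2$ fails with
probability at most $\exp(-c_1\delta^2\ell^d/32)$. Under the first
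condition there are at most $9^d\,2^{4\lambda(b\ell/m)^d}$ pairs, and
(\ref{reg}) follows. Note that regularity depends only on the coins in
$B^{+2}$ and the marks on bonds touching $B^{+2}$.

Let $\cJ$ be a set of junctions. Cut the loops that meet a pin or $\cJ$ at
all junctions and pins. The pieces are the edges of a directed graph in
which in- and out-degrees agree. Let $\chi$ be the probability that the
random walk on this graph reaches a pin before $\cJ$. Thus $\chi=1$ at the
pins and $\chi=0$ on $\cJ$; we also put $\chi=0$ at junctions without
edges. Let $\cC(\cJ)$ be the sum of $\chi$ over the endpoints of the edges
that leave $\cJ$. Because the degrees agree and $\chi$ is harmonic,
\be
\sum_{x\to y}\bigl(\chi(x)-\chi(y)\bigr)^2
=2\sum_{x\to y}\bigl(1-\chi(x)\bigr)\bigl(\chi(y)-\chi(x)\bigr)
=2\,\cC(\cJ)\,.
\label{dirichlet}
\ee
Call a junction {\it loose} if a fraction at least $\delta_1$ of its lines
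lie on loops without pins. We claim that if $R$ is a union of boxes
containing $P$ and $\cJ$, then under $\Pm_{A,R}$, for any $x\geq0$,
\be
{\rm Prob}\bigl(\mbox{all of $\cJ$ is loose and }\cC(\cJ)\geq x
\bigm|\mbox{skeleton}\bigr)\leq e^{-\delta_1x}\,.
\label{loose}
\ee

To prove this, condition also on the loops that meet neither a pin nor
$\cJ$. This fixes the graph and $\cC(\cJ)$. It also fixes the weight, since
all other loops visit $R$. Split each pin and each junction of $\cJ$ into
sinks and sources. The matchings at the other junctions are then
distributed as in (\ref{prod}), and the permutations at $\cJ$ are
independent and uniform. Let $Y$ be the number of sources at $\cJ$ whose
path ends at a pin.

Given the matchings outside $\cJ$, generate the loops through the pins by
following paths from the pins one after another. At each junction of $\cJ$,
use its outgoing edges in an independent, uniformly random order. The edges
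that remain unused lie on loops without pins. Each of the $Y$ sources is
used, so at a loose junction none of them is among the last fraction
$\delta_1$ of the order. All of $\cJ$ is therefore loose with probability
at most $(1-\delta_1)^Y$. Now (\ref{prod}), with $\phi=1-\delta_1$ at the
pins and $\phi=1$ at $\cJ$, bounds the mean of this by
$e^{-\delta_1\cC(\cJ)}$. This proves (\ref{loose}).

We label a box $B$ good if it is regular and has at most $\delta|B|$
unpinned sites. Every regular box of $E$ is good. On the event in
(\ref{key}) a fraction at least $\delta$ of all boxes is bad. We claim that
there is then a set $T$ of boxes, with at most $6n$ ancestors and
$\#E/16\leq\#T\leq\#E$, for which one of the following holds:
\begin{itemize}
\item[(a)] no box of $T$ is regular;
\item[(b)] all boxes of $T$ are regular, and the set $\cJ$ of loose
junctions in them has $\cC(\cJ)\geq c\,\delta\ell^d\,\#T$.
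\end{itemize}
If half of $E$ is irregular, we have (a). Otherwise apply (\ref{geo}) to
the regular part of $E$. If half of the $T_i$ are irregular, we again have
(a). In the remaining case keep only the triples with $T_i$ regular. Let
$T$ consist of these $T_i$, and define $\cJ$ as in (b).

For a good box $B$, let $u(B)$ be a median of $\chi$ at the last junction
of $j$, taken over the sites $j\in B$ that have one. Define $u'(B)$
likewise from the next junctions. A line that runs from a last junction $x$
through time $\beta$ to a next junction $y$ gives one edge of the graph, or
two if it passes a pin, provided its loop meets a pin or $\cJ$. It then
contributes at least $\frac12(\chi(x)-\chi(y))^2$ to (\ref{dirichlet}). We
use three families of such lines.

Let $B_1,B_2$ be good and equal or adjacent, with $u(B_1)\geq u'(B_2)$ say.
Take for $F_1$ the sites with value at least $u(B_1)$, and for $F_2$ those
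with value at most $u'(B_2)$. Both have at least $\ell^d/3$ elements, so
they are joined by at least $c_1\ell^d/18$ lines. At most
$\delta|B_2|\leq c_1\ell^d/36$ of these end at unpinned sites. The others
contribute at least $c\ell^d(u(B_1)-u'(B_2))^2$. The case of the opposite
sign is the same.

In $E_i$, take for $F_1$ the sites with value at most $u(E_i)$, and for
$F_2$ all sites with a next junction. All but $\delta|E_i|$ of the lines
between them run into a pin. They contribute at least
$c\ell^d(1-u(E_i))^2$.

The box $T_i$ is regular and bad, so it has more than $\delta|T_i|$
unpinned sites. Of these at most $\delta|T_i|/4$ have no next junction, and
at most $2\lambda\delta_1|T_i|=\delta|T_i|/4$ have one that is not loose.
Hence the set $F_2$ of sites of $T_i$ with next junction in $\cJ$ has at
least $\delta\ell^d/2$ elements. Take for $F_1$ the sites of $T_i'$ with
value at least $u(T_i')$. All lines from $F_1$ to $F_2$ run into $\cJ$, and
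they contribute at least $c\,\delta\ell^d\,u(T_i')^2$.

No line has been used more than three times. Comparing $u(B_1)$ with
$u(B_2)$ through $u'(B_2)$, we obtain
\[
\cC(\cJ)\geq c\,\delta\ell^d
\Bigl[\cE+\sum_i\bigl(1-u(E_i)\bigr)^2+\sum_iu(T_i')^2\Bigr]\,.
\]
For each $i$ the numbers $1-u(E_i)$, $u(E_i)-u(T_i')$ and $u(T_i')$ add up
to one. By (\ref{geo}) the bracket is thus at least $c\,\#T$, which gives
(b). The constant $c$ does not depend on $m$.

Now fix $T$ and put $R=(E\cup T)^{+3}$. Under $\Pm_{A,R}$ the regularity
events of boxes of $T$ at mutual distance at least 6 are independent and
obey (\ref{reg}). So (a) has measure at most
$\exp(-c_2\ell^d11^{-d}\#T)$. For (b) we sum (\ref{loose}) over all subsets
of the junctions in $T$, and obtain at most
\[
2^{\,2\lambda(b\ell/m)^d\#T}\,\exp(-c\,\delta\delta_1\ell^d\,\#T)\,.
\]
We fix $m$ so large that the second factor dominates and (\ref{reg}) holds.
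Then (a) and (b) together have $\Pm_{A,R}$-measure at most
$\exp(-c_3\ell^d\#E)$. Since $\#E\leq\#R\leq2\cdot7^d\,\#E$, the bound
(\ref{transfer}) with a small $\alpha(d,\delta)$ shows that their
$\Pm_A$-measure is at most $\exp(-c_4\ell^d\#E)$. Finally, $T$ is
determined by its tree of at most $6n$ ancestors, so there are at most
$C^n\leq C^{q\#E}$ choices of $T$. For large $\ell$ this proves (\ref{key})
with $\gamma=c_4/2$.

\vskip 6mm

Let us now return to the electrons. We may assume $\varepsilon<1$. Put
$\kappa=\varepsilon/2$, and let $\Xi$ be the projector onto
$J\leq(\frac12-\kappa)L$. We shall show that $\Xi$ has a small expectation.
Fix $\delta\leq\kappa/72$ for which (\ref{key}) holds and $1/(6\delta)$ is
an integer.

We first translate (\ref{key}) into a statement about operators. Let $E$
and $P$ be as in (\ref{key}). On the range of $\Xi$ we have
$\eta^z\leq(\frac12-\kappa)L$, so at least $\kappa L$ sites are not empty.
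The number $\sum_j(1-e_j)$ of such sites commutes with $\Xi$, and both
commute with $\rho$. For any positive integer $p$ it follows that
\begin{align}
\Tr(\rho\,\Xi\,e_P)&\leq\kappa^{-p}\,
{\rm Av}\Tr\Bigl(\rho\,e_P\prod_{i=1}^p(1-e_{j_i})\Bigr)\nonumber\\
&\leq(3/\kappa)^p\,{\rm Av}\,
\Pm_{P\cup\{j_1,\dots,j_p\}}(j_1,\dots,j_p\mbox{ are unpinned})\,.
\label{pmoment}
\end{align}
Here Av is the average over independent uniform sites $j_i$, and `unpinned'
still refers to $P$. In the second step we used that a loop through some
$(j_i,0)$ has weight zero if it contains a pin, and weight
$w_r-1\in[-1,3]$ otherwise.

The part of the last average with at least $3\delta L$ unpinned sites is
bounded by (\ref{key}). Call the other part $I$. Extend the list of sites
to $p'=p/(6\delta)$ independent sites, and include them all in $A$. New
sites that are pinned do not change the weight. So the event that exactly
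the first $p$ sites are unpinned has averaged measure at least
$(1-3\delta)^{p'}I\geq2^{-p}I$. By symmetry, and since the total mass is at
most one, this measure is at most $\binom{p'}{p}^{-1}\leq(6\delta)^p$.
Hence $I\leq(12\delta)^p$, and (\ref{pmoment}) is at most
$2^{-p}+(3/\kappa)^p\exp(-\gamma\ell^d\#E)$. Both terms are exponentially
small in $\ell^d\#E$ if we take
$p=\lfloor\gamma\ell^d\#E/(2\log(3/\kappa))\rfloor$.

Next define $W_j=e_j+\frac\delta2(1-e_j)$, and let $W_E$ be the product of
the $W_j$ over all sites in the boxes of $E$. This is the mean of $e_P$
when each of these sites is put into $P$ with probability $1-\delta/2$. By
Hoeffding's inequality, except with probability
$2^{\#E}\exp(-\delta^2\ell^d\#E/4)$, the set $P$ fills a fraction
$1-\delta$ of at least half of the boxes. Restricting $P$ to those boxes
only increases $e_P$. We conclude that there is a $\gamma_1(d,\delta)>0$
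such that for every $q\geq1/\delta$, once $\beta$ and then $L_1$ are large,
\be
\Tr(\rho\,\Xi\,W_E^\omega)\leq\exp(-\gamma_1\ell^d\,\#E)
\qquad\mbox{for }E\subset\cK,\ \ \#E=\lceil n/(2q)\rceil\,.
\label{soft}
\ee
The superscript denotes a pseudo-spin rotation $\omega\in SU(2)$, which we
may insert because $\rho\,\Xi$ is invariant.

The operator $W_j$ is strictly positive. We can therefore cover $SU(2)$ by
a finite number $q\geq1/\delta$ of sets, within each of which
$W_j^{\omega'}\leq\exp(\frac12\gamma_1b^{-d})W_j^\omega$. This fixes $q$.
Choose $\xi>0$ with $(2/\delta)^{\xi b^d}\leq e^{\gamma_1/(8q)}$. Let $J_B$
be the pseudo-spin of a box $B$, and let $\Theta_B$ be the projector onto
$J_B\geq(\frac12-\xi)|B|$. On a multiplet with a given number of single
electrons, the rotation average of $W_B$ is its normalised trace. The top
state of the multiplet has at least $2J_B$ empty sites. Hence
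\be
\Theta_B\leq(|B|+1)\,(2/\delta)^{2\xi|B|}\int d\omega\,W_B^\omega\,.
\label{coherent}
\ee

Let $\Theta$ be the projector onto states in which $\Theta_B=1$ for at
least half of the boxes of $\cK$. It is bounded by a sum of at most $2^n$
products of $n/2$ projectors $\Theta_B$. Insert (\ref{coherent}) in each
product. Whatever the $n/2$ rotations are, $\lceil n/(2q)\rceil$ of them
lie in the same set of our cover. Let $E$ be the corresponding boxes, and
use $W_B^\omega\leq1$ for the others. The integrand is then at most
$\exp(\frac12\gamma_1\ell^d\#E)\,W_E^\omega$ for a single $\omega$. By
(\ref{soft}), for large $\beta$,
\be
\Tr(\rho\,\Xi\,\Theta)\leq2^n\bigl((b\ell)^d+1\bigr)^{n/2}
e^{-\gamma_1\ell^dn/(8q)}\leq e^{-n}\,.
\label{global}
\ee

It remains to see that most boxes are ordered. Let $\langle\,\cdot\,\rangle$
be either the state $\rho$ or $\langle\,\cdot\,\rangle_N$. In both cases
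the partition function is at least one, because $H$ annihilates
$(\eta^\dagger)^N|0\rangle$. Jensen's inequality and (\ref{entropy}) give
\[
\beta\langle H\rangle\leq2\log\Tr e^{-\beta H/2}=o(1)\,L\,,
\]
where $o(1)\to0$ as $\beta\to\infty$, uniformly in $L,N,U,h$. By
translation invariance $\langle1-H^0_{j,k}\rangle=o(1)/\beta$ on every
bond. The exchange of two sites at distance $r$ is a product of exchanges
along a path, each used at most twice. By the triangle and Schwarz
inequalities, one minus this exchange is at most $4r$ times the sum of the
$1-H^0$ along the path. Since $r\leq db\ell$ within a box,
$\langle1-H^0_{j,k}\rangle=o(1)$ for all $j\neq k$ in $B$.

Now sum (\ref{h0}) over the ordered pairs $j\neq k$ in $B$. The terms with
$Q$ and $\widetilde Q$ have norm at most $C|B|$, because a sum $Q$ of $|B|$
of these fermionic operators obeys $\{Q^\dagger,Q\}\leq|B|$. The spin term
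is at most $\frac32|B|$, and $X_j\leq\frac14$. So the sum is at most
$2J_B^2+\frac12|B|^2+C|B|$, which implies
\[
\frac12-\frac{J_B}{|B|}\leq\frac C{|B|}
+\frac1{|B|^2}\sum_{j\neq k}(1-H^0_{j,k})\,.
\]
Markov's inequality gives $\langle1-\Theta_B\rangle=o(1)$, and then
$\langle1-\Theta\rangle=o(1)$. We fix $\beta_0$ so large that all the
preceding estimates hold and
$\langle1-\Theta\rangle\leq\min(\kappa,\frac18)$.

At fixed $\beta\geq\beta_0$ the number $n=2^K$ grows like a positive power
of $L$. By (\ref{global}), $\Tr(\rho\,\Xi)\leq\frac14$ for large $L$. The
states with an even number of electrons have $\rho$-weight at least
$\frac12$, since
\[
\Tr\bigl((-1)^{N_\up+N_\down}e^{-\beta H}\bigr)
=\Ex\prod_{\rm loops}(2-y_\up^r-y_\down^r)\geq0\,.
\]
So the even multiplets with $J>(\frac12-\kappa)L$ have weight at least
$\frac14$. If $\kappa\leq D\leq1-\kappa$, each of them contains a state
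with $2N$ electrons. This sector thus has weight at least $1/(4(L+1))$, and
\[
\langle\Xi\rangle_N\leq4(L+1)\,e^{-n}+\langle1-\Theta\rangle_N\leq2\kappa
\]
for large $L$. In this sector $\eta^z=(\frac12-D)L$ and
$\eta^\dagger\eta=J(J+1)-\eta^z(\eta^z+1)\geq J^2-(\eta^z)^2$. Therefore
\[
L^{-2}\langle\eta^\dagger\eta\rangle_N
\geq(\tfrac12-\kappa)^2(1-2\kappa)-(\tfrac12-D)^2\geq D(1-D)-2\kappa\,.
\]
For the other values of $D$ the same lower bound is trivial, because
$D(1-D)<\kappa$. The upper bound follows from $J\leq L/2$, which gives
$\eta^\dagger\eta\leq N(L-N+1)$. This completes the proof of (\ref{main}).

\vskip 6mm

We close with the scope of the result. Because (\ref{main}) is uniform in
$U$, it contains the long-range order of the spin-$\frac12$ ferromagnet on
tori of any dimension $d\geq3$ as the limit $U\to-\infty$. The restriction
on $d$ is the one expected from the Mermin-Wagner theorem \cite{mw}. We have
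made no attempt to obtain a realistic value of $\beta_0$. For $U+2|h|>0$
the weights (\ref{loops}) of long even loops are negative and our argument
does not apply. Whether the superconducting ground states found in
\cite{eks2} for $U>0$ keep their order at positive temperature is not
decided here.

\frenchspacing
\end{document}
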